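# Discrete Scaling of Triatomic Efimov Resonances to Second Order in the Interaction Range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the law obeyed by the positions of triatomic Efimov resonances for three identical bosons with a finite-range pair potential. The potential may have a van der Waals tail and is tuned toward the first pole of the scattering length $a$. We prove that the ratio of consecutive positions converges to 22.694, and we determine the deviations through second order in the range. They are governed by a universal exponent $s=1.00624+0.35285\,r_e/a+0.2775\,(r_e/a)^2$, where $r_e$ is the effective range. The first-order term gives in closed form a constant previously known numerically, and the second-order term is new. An extrapolation from the two resonances measured in cesium suggests a next ratio of about 22.3.

---

Three bosons with resonant pair interactions can form an infinite series of weakly bound states, each a magnified copy of the one before [1,2]. Since the first evidence for these Efimov states in cesium [3], ultracold gases have made it possible to ask how closely real atoms follow this discrete scaling.

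The cleanest observables are the negative scattering lengths $a_-^{(n)}$ at which a trimer meets the three-atom threshold and causes a recombination resonance. For zero-range interactions, consecutive positions differ by $\lambda=e^{\pi/s_0}=22.694$, with $s_0=1.0062378$. Huang *et al.* [4] observed the second resonance in Cs and found $a_-^{(1)}/a_-^{(0)}=21.0(1.3)$, later updated to 21.1(1.3) or 21.4(1.3), depending on a thermal correction [5]. They called for an accurate theory of the deviations from $\lambda$.

Numerical work gives these deviations model by model [6–8]. The most accurate general description that we know of comes from effective field theory at first order in the range [9,10]. There the $n$th resonance is displaced by $({\rm const}-n\sigma)r_e$, with the numerically determined value $\sigma=1.095$. After a renormalization-group improvement, the relative error is estimated to be of order $n\lambda^{-2n}$ [10].

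This Letter carries the scaling law one order further and proves it from the three-body Schrödinger equation, with a relative remainder $O(\lambda^{-(5/2-\delta)n})$ for every $\delta>0$. The advance is theoretical. We report no new measurement, and the error bar of Refs. [4,5] stands.

We set $\hbar=m=1$ and let the bosons interact in pairs through $gV(r)$. The potential may take either sign and satisfies $|V|\le C(1+r)^{-6}$. We assume that $-\Delta+V$ has a zero-energy resonance and no negative eigenvalue, so that $a\to-\infty$ as $g$ increases to 1. The positions $a_-^{(n)}$ are the consecutive values of $a$ at which three bosons have a bound state of zero energy and zero angular momentum. The derivation also covers two-channel models of the type used in Ref. [6], for any Feshbach resonance width.

We start from the symmetrized Faddeev equation [11,12]. The Supplemental Material reduces it exactly to an equation $T_\mu\phi=0$ for one function of $k=\sqrt3p/2$, where $p$ is the spectator momentum. With a suitable unit of length, $0<k<1$ and

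$$T_\mu=\frac{\mu}{k}+1+Rk-K+d(k)-N,\qquad \mu=-\frac1a,\quad R=-\frac{r_e}{2}.\tag{1}$$

Here $K$ is the zero-range exchange operator [13],

$$(K\phi)(k)=\int\mathcal K(k/k')\,\phi(k')\frac{dk'}{k'},\qquad \mathcal K(y)=\frac{4}{\sqrt3\,\pi}\ln\frac{1+y+y^2}{1-y+y^2}.$$

The first four terms have the form of Petrov's narrow-resonance equation [14], except that $R$ may be negative. All other information about $V$ is contained in a function $d=O(k^{5/2})$ and an integral operator $N$ that acts like a three-body force.

On the full half-line, $1-K$ multiplies $k^z$ by [2,15]

$$L(z)=1-\frac{8}{\sqrt3}\,\frac{\sin(\pi z/6)}{z\cos(\pi z/2)},$$

which vanishes at $z=\pm is_0$. The terms $\mu/k$ and $Rk$ shift the power by one unit. Series in shifted powers are familiar from Refs. [9,16]. Here, as for Mathieu's equation, we also leave the exponent free and write

$$F(k)=\sum_{j=-2}^{2}c_jk^{is+j},\qquad L(is+j)c_j+\mu c_{j+1}+Rc_{j-1}=0\quad(|j|\le2),\tag{2}$$

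with $c_0=1$ and $c_{\pm3}=0$. Eliminating the $c_j$ leaves only the combination $\varepsilon=\mu R=r_e/2a$:

$$L(is)=2\,\mathrm{Re}\,\frac{\varepsilon}{L(1+is)-\varepsilon/L(2+is)}.\tag{3}$$

This equation has a real analytic solution $s=s_0+s_1\varepsilon+s_2\varepsilon^2+\dots$. Define

$$W(s)=L(is),\qquad P_1(s)=\mathrm{Re}\frac{2}{L(1+is)},\qquad P_2(s)=\mathrm{Re}\frac{2}{L(1+is)^2L(2+is)}.$$

Expanding Eq. (3) gives

$$s_1=\frac{P_1}{W'}=0.70569,\qquad s_2=\frac{P_2+s_1P_1'-\tfrac12s_1^2W''}{W'}=1.1098,\tag{4}$$

with all functions evaluated at $s_0$ (Table I).

| Quantity | Value |
|---|---|
| $L(1+is_0)$ | $0.90439-1.03768\,i$ |
| $L(2+is_0)$ | $1.82090-0.16145\,i$ |
| $W'$, $W''$ | $1.35278$, $-1.53164$ |
| $P_1$, $P_1'$ | $0.95465$, $1.76998$ |
| $P_2$ | $-0.12910$ |

*TABLE I. Values of the elementary functions that enter Eq. (4).*

Our main result is the following. *For every potential specified above there are a length $\ell>0$ and real constants $\theta_1,\theta_2$ such that, for every $\delta>0$, the positions $a=a_-^{(n)}$ satisfy*

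$$\boxed{\left[s_0+s_1\frac{r_e}{2a}+s_2\Big(\frac{r_e}{2a}\Big)^2\right]\ln\frac{|a|}{\ell}+\frac{\theta_1}{a}+\frac{\theta_2}{a^2}=n\pi+O\big(|a|^{-5/2+\delta}\big)}\tag{5}$$

*as $n\to\infty$. Here $r_e$ is the effective range at the same coupling as $a$.* To this order the coefficient of the logarithm depends on the potential only through $r_e/a$. The shape of the potential, its tail and its higher partial waves otherwise affect only $\ell$, $\theta_1$ and $\theta_2$.

Solving Eq. (5) to first order gives

$$a_-^{(n)}=-\ell\lambda^n-n\sigma r_e-\frac{\theta_1}{s_0}+O(n^2\lambda^{-n}),\qquad \sigma=\frac{\pi s_1}{2s_0^2}=1.09480.$$

This proves the relation of Ref. [10] for $a_-^{(n)}$, and the agreement with its numerical $\sigma$ is an independent check of Eq. (3). An earlier analytic expression [9] agreed with that number only to within 5% [10]. For the Efimov period we obtain

$$\frac{a_-^{(n+1)}}{a_-^{(n)}}=\lambda-(\lambda-1)\sigma\,\frac{n\,r_e}{|a_-^{(n)}|}+O(\lambda^{-n}),\qquad(\lambda-1)\sigma=23.751.\tag{6}$$

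The period therefore approaches $\lambda$ from below if $r_e>0$ at the pole, and from above if $r_e<0$. At second order, Eq. (5) supplies the error term of order $n\lambda^{-2n}$ left in Ref. [10], without any further three-body parameter. The constant $\theta_2$ then accounts for the whole term of order $\lambda^{-2n}$.

To illustrate the size of these effects in Cs, we use the van der Waals formula $r_e=r_\infty(1-2\bar a/a+2\bar a^2/a^2)$ [17]. Here $\bar a=96.6\,a_0$, $r_\infty=282\,a_0$, and $a_0$ is the Bohr radius. At $a_-^{(0)}=-943\,a_0$ [5], the first-order and second-order changes of the exponent are $-0.129$ and $+0.037$. The new term is thus more than a quarter of the known one.

A change of the length in the logarithm only redefines the constants, so the left side of Eq. (5) can be written as $s\ln(|a|/r_\infty)+t_0+t_1r_\infty/a+t_2(r_\infty/a)^2$. Fixing $t_0$ and $t_1$ by $a_-^{(0)}$ and $a_-^{(1)}=-20190(1200)\,a_0$ [4] gives $t_1=-0.11(21)+0.31\,t_2$ and

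$$a_-^{(2)}/a_-^{(1)}\approx22.29(8)-0.09\,t_2.\tag{7}$$

The uncertainty in parentheses is the propagated experimental one. We expect $t_2$ to be of order unity.

Equation (7) is an extrapolation and is not part of the proof. It applies an asymptotic law at $n=0$, and real Cs has deeply bound dimers, which our assumptions exclude. Equation (5) also does not predict the first ratio, because it leaves $\theta_1$ undetermined. The difference between the measured first ratio and the single-channel value 16.7 [8] is therefore not explained here.

Earlier rigorous work on regular potentials established the existence of infinitely many trimers [11] and the leading logarithmic growth of their number [12,18]. Such a count does not imply that consecutive ratios converge. The geometric law for the energies has been proved in zero-range models [19–21], and Ref. [21] notes that it is missing from the work on regular potentials. To our knowledge, Eq. (6) is the first proof of the geometric law for resonance positions with regular potentials. We do not treat the energies at $a=\infty$. The logarithms recently studied in Ref. [22] are a different effect, which concerns the near-threshold energy at zero range.

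In conclusion, discrete scaling of the triatomic resonances survives a finite interaction range in a simple form. Through second order, Efimov's exponent becomes a universal function of $r_e/a$, and the three-body phase becomes a quadratic polynomial in $1/a$.

The natural next steps are to include decay into deep dimers and to treat the recombination minima at $a>0$. Those features could provide the additional input needed to test Eq. (5) in an experiment.

## Supplemental Material

Throughout, $\alpha$ is any number in $(0,1/2)$. The constants implied by $\lesssim$ may depend on $V$ and on the exponents, but not on $\mu$.

### Two-Body Input

Write $V=-vJv$ with $v=|V|^{1/2}$ and $J(r)=\pm1$. On the even functions in $L^2(\mathbb R^3)$ define

$$B(k)=v(-\Delta+k^2)^{-1}v,\qquad A(k)=J/g-B(k),\qquad e(\mathbf Q)=v\cos(\mathbf Q\cdot\mathbf r).$$

Since $v\lesssim(1+r)^{-3}$, both $e$ and $\nabla e$ are bounded in norm. Splitting the radial integrals at $r=1/Q$ and $r=1/|\mathbf Q-\mathbf Q'|$ gives

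$$\|e(\mathbf Q)-v\|\lesssim Q^{3/2},\qquad\|\nabla e(\mathbf Q)-\nabla e(\mathbf Q')\|\lesssim|\mathbf Q-\mathbf Q'|^{1/2}.\tag{S1}$$

From $|e^{-kr}-1+kr|\le|k|^2r^2/2$ we also have, in Hilbert–Schmidt norm and for $\mathrm{Re}\,k\ge0$,

$$B(k)=B(0)-\frac{k}{4\pi}|v\rangle\langle v|+O(k^2).\tag{S2}$$

At $g=1$ the zero-energy solution is unique, positive and falls off as $1/r$ [23]. Hence the kernel of $A(0)$ is spanned by one vector $u$ with $\langle v,u\rangle=1$.

Let $\Pi$ project onto $v^\perp$ and put $M(k)=\Pi A(k)\Pi$, a Fredholm operator of index zero on $v^\perp$. If $M(0)\psi=0$ at $g=1$, then $A(0)\psi$ is a multiple of $v$. Pairing with $u$ shows that the multiple vanishes, so $\psi\propto u$ and thus $\psi=0$. Therefore $M(k)$ is invertible for small $k$ and $g$ near 1.

Define $u_k$, $\Delta$ and the form factor $f_k$ by

$$\langle v,u_k\rangle=1,\qquad A(k)u_k=\frac{\Delta(k)}{4\pi}\,v,\qquad f_k(Q)=\langle u_k,e(\mathbf Q)\rangle.$$

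Since $\Pi v=0$, Eq. (S2) gives $u_k-u_0=M(k)^{-1}\Pi[B(k)-B(0)]u_0=O(k^2)$. The equation for $u_0$ shows that $|u_0|\lesssim v$. Because $\int|V|r^{5/2}d^3r<\infty$, it follows that

$$f_0(Q)=1+\beta Q^2+\rho(Q),\qquad|\nabla^j\rho|\lesssim Q^{5/2-j}\quad(j\le2).\tag{S3}$$

The expression $\Delta=4\pi\langle u_k,A(k)u_k\rangle$ is stationary under variations orthogonal to $v$. Replacing $u_k$ by $u_0$ therefore costs $O(k^4)$, and for some constant $C_1$

$$\Delta(k)-\Delta(0)=\frac{2k^2}{\pi}\int_0^\infty\frac{f_0(Q)^2\,dQ}{Q^2+k^2}+O(k^4)=k+C_1k^2-2\beta k^3+O(k^{7/2}).$$

The cubic term disappears on rescaling:

$$(1+\beta k^2)^2\Delta(k)=\mu+k+Rk^2+k\,d(k),\qquad d=O(k^{5/2}).\tag{S4}$$

To identify $\mu$ and $R$, use the $t$ matrix $-vA^{-1}v$, where $A^{-1}=4\pi|u_k\rangle\langle u_k|/\Delta+M^{-1}\Pi$. Pairings are taken bilinear when parameters are complex. At $k=-iQ$, Eq. (S1) gives the $s$-wave amplitude

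$$(Q\cot\delta_0-iQ)^{-1}=f_k(Q)^2/\Delta+O(Q^3).$$

Hence $Q\cot\delta_0=\mu-RQ^2+o(Q^2)$, so that $\mu=-1/a$ and $R=-r_e/2$.

At $g=1$ we have $d\mu/d(1/g)=4\pi\langle u,B(0)u\rangle>0$, so $\mu$ can replace $g$ as the parameter. The quantities constructed in this subsection and the next are analytic in $\mu$, with bounds uniform in a complex neighborhood of zero. By Cauchy's estimates, the bounds also hold for their $\mu$ derivatives.

### Reduction to a One-Dimensional Equation

For a zero-energy state $\Psi$, let $\chi=gJv\Psi$, with $Jv$ acting on one pair. As a function of the spectator momentum it satisfies $(A-2X)\chi=0$, where $A$ acts as $A(k)$ and

$$(X\chi)(\mathbf p)=\int\frac{d^3q}{(2\pi)^3}\,\frac{e(\mathbf q+\mathbf p/2)\,\langle e(\mathbf p+\mathbf q/2),\chi(\mathbf q)\rangle}{D},\qquad D=p^2+q^2+\mathbf p\cdot\mathbf q.$$

Resonances correspond to square-integrable, rotationally invariant solutions. We write $k'=\sqrt3q/2$.

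The operator $X$ is compact. Indeed, the part of the free resolvent with $D<D_0$ gives a Hilbert–Schmidt operator, and the rest has norm at most $\|V\|_\infty/D_0$. With $\varpi=\min(p,1)$, the operator $\varpi^{-\alpha}X$ is bounded, because $\int_{p<1}p^{-2\alpha}D^{-2}d^3p\,d^3q<\infty$.

Choose a small cutoff in $k$ and take it as the unit of momentum, so that $|Rk+d|\le k/4$ for $k<1$. Decompose

$$\chi(\mathbf p)=1_{k<1}\,k^{-2}\phi(k)\,(1+\beta k^2)u_k+\chi_\perp(\mathbf p),$$

where $\chi_\perp(\mathbf p)\perp v$ for $k<1$. The operator $A$ does not couple the two parts. We claim that eliminating $\chi_\perp$ yields Eq. (1) on $L^2((0,1),dk/k)$, with

$$(N\phi)(k)=k\int_0^1r(k,k')\phi(k')\,dk',\qquad|r(k,k')-r(k,0)|\lesssim\frac{k'^{\,1+\alpha}}{k+k'},\tag{S5}$$

where $r$ is real, symmetric and bounded. There are two contributions to $r$.

*Direct exchange.* Put $\tilde f_k=(1+\beta k^2)f_k$. The $\phi$–$\phi$ exchange kernel is $\tilde f_k(|\mathbf q+\mathbf p/2|)\,\tilde f_{k'}(|\mathbf p+\mathbf q/2|)/D$. Its part $1/D$ gives $K$, and the angular average of the rest contributes to $r$. For $\mathbf Q=\mathbf q+\mathbf p/2$ we have $Q^2+k^2=D$, and so

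$$\tilde f_k(Q)=1+\beta D+\rho(Q)+k^2\langle\psi_k,e(\mathbf Q)-v\rangle$$

with bounded vectors $\psi_k$. The other factor has the same form. The rest is therefore $2\beta+O((p+q)^{1/2})$, which proves (S5) for $q\ge p/4$.

For $q<p/4$, expand to first order in $\mathbf q$. The linear term averages to zero. By (S1) and (S3), the remainder is $\lesssim q^2p^{-3/2}+q^{3/2}\lesssim q^{3/2}/p$.

*Elimination of $\chi_\perp$.* The value $\phi(k')$ couples to $\chi_\perp$ through the function $Y_{k'}(\mathbf p)$. This is the angular average over $\mathbf q$ of $\Pi e(\mathbf q+\mathbf p/2)\tilde f_{k'}(|\mathbf p+\mathbf q/2|)/D$, with $\Pi$ omitted for $k>1$. The same two cases give

$$\|Y_{k'}(\mathbf p)\|\lesssim\min(p^{-1/2},p^{-2}),\qquad\|Y_{k'}(\mathbf p)-Y_0(\mathbf p)\|\lesssim\min(p^{-1/2},q^{3/2}p^{-2}).$$

Integrating the squares over $\mathbf p$, we find

$$\|\varpi^{-\alpha}Y_{k'}\|\lesssim1,\qquad\|\varpi^{\alpha}(Y_{k'}-Y_0)\|\lesssim k'^{\,1+\alpha}.\tag{S6}$$

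The $\chi_\perp$ block is $A_\perp-2X_\perp$. Here $A_\perp$ equals $M(k)$ for $k<1$ and $A(k)$ for $k>1$. It has a bounded inverse, since the pair has no bound state. Suppose that the block has an inverse $G$ at $g=1$. The identity $G=A_\perp^{-1}+2A_\perp^{-1}X_\perp G$ shows that $\varpi^{-\alpha}G\varpi^\alpha$ is bounded. The contribution to $r$ is a constant times $\langle GY_k,Y_{k'}\rangle$, and it satisfies (S5) by (S6).

If instead the block has a kernel at $g=1$, that kernel is finite-dimensional and lies in $\varpi^\alpha L^2$. We then eliminate only its orthogonal complement. The remaining amplitudes are kept as values of $\phi$ at finitely many extra points, each with unit measure, $k=1$ and $\mathcal K=0$. Their couplings are absorbed in $r$, which still obeys (S5). Everything below applies, with $F$ and $\hat w$ set to zero at these points.

We need one positivity property. Write $T_\mu=T_0+\mu T_1+\mu^2T_2+\dots$, where $T_1$ includes $1/k$. Let $w\neq0$ solve $T_0w=0$ with $w/k$ square integrable, and let $\chi$ be the corresponding full solution. By stationarity, $\langle w,T_1w\rangle$ is a positive multiple of $\langle\chi,J\chi\rangle=\langle\chi,(B+2X)\chi\rangle$. Now $B+2X=3vG_0\mathcal Sv\ge0$, where $G_0$ is the inverse kinetic energy and $\mathcal S$ is the symmetrizer. A vanishing expectation value would force $J\chi=0$. Thus

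$$\langle w,T_1w\rangle>0.\tag{S7}$$

For a two-channel model with a smooth, rapidly decreasing, radial form factor $f$ with $f(0)=1$, the pair space is one-dimensional. One has $e=f$, $\Pi=0$ and

$$4\pi A(k)=\mu+R^*k^2+\frac{2k^2}{\pi}\int_0^\infty\frac{f^2\,dQ}{Q^2+k^2},\qquad R^*\ge0.$$

Equations (S4) and (S5) follow as above, and (S7) follows from $\partial_\mu A>0$. These three properties and analyticity in $\mu$ are all that we use from here on.

### Solvability at the Two Ends

Norms now refer to the measure $dk/k$. Let $\mathcal H_\gamma$ be the space with norm $\|\phi\|_\gamma=\|k^{-\gamma}\phi\|$. We write $\phi\prec k^\nu$ if $\phi\in\mathcal H_\gamma$ for every $\gamma<\nu$. Likewise, an error is $\prec\mu^\nu$ if its norm is $O(\mu^\gamma)$ for every $\gamma<\nu$.

We use two known facts.

1. The only zeros of $L$ in $|\mathrm{Re}\,z|<3$ are the simple zeros $\pm is_0$ [1,2].
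2. On a half-line, the identity minus convolution with an integrable kernel is Fredholm if its symbol has no zero. Its index is minus the winding number of the symbol [24].

*Short distances.* Let $0<\gamma<1$. On $\mathcal H_{\pm\gamma}$, the operator $(1+Rk+d)^{-1}T_0$ differs from $1-K$ by a compact operator. In the variable $\ln k$, the symbol of $1-K$ is $L(\pm\gamma+it)$, so $T_0$ is Fredholm on both spaces. The two indices are opposite by duality, and they differ by 2 by the argument principle. The smaller space has the smaller index, so the index on $\mathcal H_\gamma$ is $-1$.

Let $Z$ be the kernel in $\mathcal H_\gamma$. The kernel in $\mathcal H_{-\gamma}$ is then spanned by $Z$ and one further real function $U$. For $h\in\mathcal H_\gamma$, the equation $T_0w=h$ is solvable in $\mathcal H_\gamma$ exactly when $h$ is orthogonal to $Z$ and $U$.

Such solutions have the following decay:

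$$h-{\rm const}\cdot k\prec k^\nu,\quad\gamma<\nu\le\tfrac52\qquad\Longrightarrow\qquad w\prec k^\nu.\tag{S8}$$

To see this, note that $Nw-{\rm const}\cdot k\prec k^{5/2}$ by (S5). Suppose $w\in\mathcal H_{\gamma'}$, and extend $w$ by zero to $k>1$. On $k<1$, the function $(1-K)w$ is a multiple of $k$ plus an element of $\mathcal H_{\gamma''}$, for any $\gamma''<\min(\gamma'+1,\nu)$. On $k>1$ it is $O(1/k)$.

Its Mellin transform $L(z)\int k^{-z}w\,dk/k$ therefore continues to $0<\mathrm{Re}\,z<\gamma''$, with at most a simple pole at $z=1$. The function $1/L$ is bounded and analytic for $\gamma\le\mathrm{Re}\,z\le5/2$, and it vanishes at $z=1$. The Paley–Wiener theorem gives $w\in\mathcal H_{\gamma''}$, and iteration proves (S8). In particular, $Z$ does not depend on $\gamma$, and $T_1$ is positive definite on $Z$ by (S7).

*Long distances.* In the variable $y=k/\mu$, the first four terms of Eq. (1) become $\hat T+\varepsilon y$. We consider $\hat T=1/y+1-K$ on $(0,\infty)$, require $\hat w/y$ to be square integrable near zero, and measure decay at $y\to\infty$. The operator $\hat T(1+1/y)^{-1}$ equals $1-1_{y>1}K1_{y>1}$ up to a compact operator. The index count and (S8) therefore hold with $k$ replaced by $1/y$.

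Here there is no decaying zero mode. If $\hat T\hat w=0$, then $\hat w_t(y)=\hat w(ty)$ satisfies $\hat T\hat w_t=(1-1/t)\hat w_t/y$. Thus $\langle\hat w,\hat w_t/y\rangle=0$ for $t\ne1$, and letting $t\to1$ gives $\hat w=0$.

Finally, $\mathcal K(y)=\mathcal K(1/y)=c_*y+O(y^3)$ at small $y$, with $c_*=8/(\sqrt3\pi)$. For $1<\nu\le5/2$ this implies

$$\hat w\prec y^{-\nu}\quad\Longrightarrow\quad K\hat w-\frac{c_*}{y}\int_0^\infty\hat w\,dy\prec y^{-\nu}.\tag{S9}$$

### Construction of the Resonant State

We restrict $F$ of Eq. (2) to $\mu<k<1$ and correct the resulting errors at each end. Put $z=is(\varepsilon)$. The $c_j$ are analytic in $\mu$, with $c_{-1}=O(\mu)$ and $c_{-2}=O(\mu^2)$. The rescaled coefficients $\hat c_j=\mu^jc_j$ are analytic functions of $\varepsilon$ alone.

*Action of $K$.* For $k<1$ define

$$I_\xi(k)=\int_1^\infty\mathcal K(k/t)\,t^\xi\frac{dt}{t}=\frac{c_*k}{1-\xi}+O(k^3),$$

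continued analytically to $\mathrm{Re}\,\xi<3$. Then

$$K\big(k^\xi1_{\mu<k<1}\big)=-I_\xi(k)+\begin{cases}[1-L(\xi)]k^\xi-\mu^\xi I_{-\xi}(\mu/k),&\mu<k<1,\\ \mu^\xi I_\xi(k/\mu),&k<\mu.\end{cases}$$

This is immediate for $|\mathrm{Re}\,\xi|<1$. It extends to $|\mathrm{Re}\,\xi|<3$, $\xi\ne\pm1$, because the left side is entire in $\xi$.

*Action of $N$.* For $\mathrm{Re}\,\xi\ge-2$ and $\xi\ne-1$ define

$$N_\xi(k)=\frac{k\,r(k,0)}{\xi+1}+k\int_0^1[r(k,k')-r(k,0)]\,k'^{\,\xi}dk',\qquad\zeta=\sum_j\frac{\hat c_j}{z+j+1}.$$

By (S5),

$$N(F1_{k>\mu})=\sum_jc_jN_{z+j}-\mu^{z+1}\zeta\,k\,r(k,0)+O\big(\mu^2\min(k,\mu)^\alpha\big).$$

Up to a multiple of $k$, the function $N_{z+j}$ is $\prec k^{5/2}$ for $j\ge0$, $\prec k^{3/2}$ for $j=-1$, and $\prec k^{1/2}$ for $j=-2$. The first and last statements follow directly from (S5) and the symmetry of $r$. For $j=-1$, the quotient $N_{z-1}/k$ equals a constant plus

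$$[r(k,0)-r(0,0)]\frac{k^z}{z}+\int_k^1[r(k,k')-r(0,k')]k'^{\,z-1}dk'+\int_0^k[r(k,k')-r(k,0)-r(0,k')+r(0,0)]k'^{\,z-1}dk',$$

and each of these terms is $O(k^\alpha)$.

*The two errors.* Collecting terms and using the recursion (2), we obtain, up to an error $\prec\mu^{5/2}$,

$$T_\mu(F1_{k>\mu})=h(k)+\mu^z\hat h(k/\mu)+\mu^{z+1}\zeta\,k\,r(k,0),\tag{S10}$$

where

$$h=Rc_2k^{z+3}+dF+\sum_jc_j(I_{z+j}-N_{z+j}),$$

$$\hat h(y)=\begin{cases}\hat c_{-2}\,y^{z-3}+\sum_j\hat c_jI_{-z-j}(1/y),&y>1,\\-\varepsilon\hat c_2\,y^{z+3}-\sum_j\hat c_jI_{z+j}(y),&y<1.\end{cases}$$

Let $h_j$ be the Taylor coefficients of $h$ in $\mu$, and let $\hat h_j$, $\zeta_j$ be those of $\hat h$, $\zeta$ in $\varepsilon$. Differentiating the exponent $z$ only produces logarithms. The remainders after second order thus have norm $O(\mu^3)$, and for $j=0,1,2$

$$h_j-{\rm const}\cdot k\prec k^{5/2-j},\qquad\hat h_j-c_*\zeta_j/y\prec y^{-3}.$$

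*The corrections.* Work with $\gamma=1/4$. Choose a real, bounded function $\omega$, supported away from zero, that is orthogonal to $Z$ but not to $U$. Choose a compactly supported $\hat\omega$ in the same way for $\hat T$. For $j=0,1,2$ solve successively

$$T_0w_j+T_1w_{j-1}+T_2w_{j-2}+h_j=b_j\omega,\qquad\hat T\hat w_j+y\hat w_{j-1}+\hat h_j=\hat b_j\hat\omega,$$

where terms with negative index vanish. The numbers $b_j$ and $\hat b_j$ enforce orthogonality to $U$ and to its long-distance counterpart. Orthogonality to $Z$ holds for $j=0$ because $h_0=T_0F|_{\mu=0}$. For $j=1,2$ it is achieved by adding an element of $Z$ to $w_{j-1}$, which (S7) allows.

Equation (S8) gives $w_j\prec k^{5/2-j}$ and $\hat w_j\prec y^{-5/2+j}$. Comparing the $1/y$ terms with the help of (S9) gives

$$\int_0^\infty\hat w_j\,dy=\zeta_j\qquad(j=0,1).\tag{S11}$$

Moreover, $b_0\ne0$. Otherwise $F|_{\mu=0}+w_0$ and its complex conjugate would be zero modes in $\mathcal H_{-\gamma}$ that behave as $k^{\pm is_0}$. They would be independent modulo $Z$, contrary to the index count. For the same reason $\hat b_0\ne0$.

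Set $w=\sum\mu^jw_j$, $b=\sum\mu^jb_j$, $\hat w=\sum\varepsilon^j\hat w_j$, $\hat b=\sum\varepsilon^j\hat b_j$, and define

$$\Phi=(F+w)1_{k>\mu}+\mu^z\hat w(k/\mu)\qquad(k<1).$$

The operator $T_\mu-\mu/k$ is uniformly bounded. The terms of $T_\mu\Phi$ not yet accounted for are therefore controlled by $N\hat w$ and by the following quantities:

- $w$ and $(\mu/k)(w_0+\mu w_1)$ on $k<\mu$;
- $\mu^3w_2/k$ on $k>\mu$;
- $\hat w$ on $y>1/\mu$;
- $\varepsilon^3y\hat w_2$ and $d\,\hat w$ on $y<1/\mu$.

Each listed quantity is $\prec\mu^{5/2}$, by the decay of $w_j$ and $\hat w_j$.

In $N\hat w$, Eq. (S5) allows us to replace $r(k,k')$ by $r(k,0)$ with an error $\prec\mu^{5/2}$. What remains is $\mu k\,r(k,0)\int_0^{1/\mu}\hat w\,dy$. By (S11), this integral equals $\zeta$ up to an error $\prec\mu^{3/2}$, so this contribution cancels the last term of (S10). We arrive at

$$T_\mu\Phi-b\,\omega(k)-\mu^{z}\hat b\,\hat\omega(k/\mu)\prec\mu^{5/2}.\tag{S12}$$

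Now take $\phi=\mathrm{Im}(\bar b\,\Phi)$. Its norm grows as $|\ln\mu|^{1/2}$, because $\Phi-k^z1_{k>\mu}$ has bounded norm. The term in $\omega$ drops out of $T_\mu\phi$. The term in $\hat\omega$ also drops out when

$$s(\varepsilon)\ln(1/\mu)+\arg b-\arg\hat b=n\pi.\tag{S13}$$

The derivative of the left side with respect to $\ln(1/\mu)$ tends to $s_0$. For every large $n$ there is thus exactly one small solution $\tilde\mu_n$.

For $\mu>0$, the operator $K+N$ is compact relative to $\mu/k$, so the self-adjoint operator $T_\mu$ has discrete spectrum below $3/4$. It follows that $T_{\tilde\mu_n}$ has an eigenvalue $\tau\prec\tilde\mu_n^{5/2}$.

### Locating and Counting the Resonances

*Small eigenvalues cross zero.* Fix $0<\gamma<1/4$. Let $T_\mu\phi=\tau\phi$ with $\|\phi\|=1$ and $|\tau|\le\mu^{3/2}$, and put $S=\|y^{-1/2}\phi\|$. We claim that $S\ge\mu^{2\gamma}$ for small $\mu$.

Since $T_\mu-\mu/k$ is bounded on $\mathcal H_{1/2}$, the eigenvalue equation gives $\|y^{-3/2}\phi\|\lesssim S$. Hence $\|y^{-1-\gamma}\phi\|\lesssim S$, and

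$$\|T_0\phi\|_\gamma\lesssim\mu^{-\gamma}S+\mu\|\phi\|_\gamma.$$

Suppose that $S<\mu^{2\gamma}$ along a sequence $\mu\to0$. As $T_0$ is Fredholm on $\mathcal H_\gamma$, we have $\phi=w+o(1)$ with $w\in Z$ and $\|w\|\to1$. Pairing the eigenvalue equation with $w$ gives $\tau=\mu\langle w,T_1w\rangle+o(\mu)$. By (S7) this contradicts $|\tau|\le\mu^{3/2}$, which proves the claim.

The Hellmann–Feynman formula now gives, on every analytic branch of such eigenvalues,

$$\mu\frac{d\tau}{d\mu}=S^2+O(\mu)\ge\tfrac12\mu^{4\gamma}.\tag{S14}$$

Since $\gamma$ can be arbitrarily small, the eigenvalue found above vanishes at a point $\mu_n$ with $\ln(\mu_n/\tilde\mu_n)\prec\tilde\mu_n^{5/2}$. This point is an exact resonance.

*Only finitely many resonances are missed.* By (S14), all zero crossings at small $\mu$ have the same direction. The number of resonances between $\mu$ and a fixed small value is therefore at most the number of negative eigenvalues of $T_\mu$.

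To bound that number we first estimate the symbol. With $\vartheta=\pi t/6$,

$$\frac{d\ln[1-L(it)]}{d\ln t}=\vartheta\coth\vartheta-1-3\vartheta\tanh3\vartheta.$$

The right side decreases, since its $\vartheta$ derivative is at most $\tanh\vartheta-3\tanh3\vartheta<0$. Put $\eta=s_0W'(s_0)/2\approx0.68$. Taking the tangent at $t=s_0$, and then using the concavity of $x^\eta$, we obtain

$$1-L(it)\le(s_0/|t|)^{2\eta}\le1-\eta+\eta s_0^2/t^2.$$

Next, $k^{-1/2}Nk^{-1/2}$ is Hilbert–Schmidt and continuous in $\mu$. Hence $N\le k/4$ on a fixed subspace of finite codimension. With the further condition $\int\phi\,dk/k=0$, we can write $\phi=d\psi/dx$, where $x=\ln k$ and $\psi$ vanishes at both ends. On this subspace

$$\langle\phi,T_\mu\phi\rangle\ge\int_{-\infty}^0\Big[\big(\eta+\mu e^{-x}-\tfrac12e^x\big)\psi'^2-\eta s_0^2\psi^2\Big]dx.$$

The coefficient of $\psi'^2$ exceeds $\eta-1/2>0$. On $\ln\mu<x<0$ it differs from $\eta$ by a function of bounded $L^1$ norm, so the Prüfer angle advances there by $s_0\ln(1/\mu)+O(1)$. On $x<\ln\mu$ the coefficient exceeds $\mu e^{-x}$, and this region contributes a number of negative eigenvalues that is bounded independently of $\mu$. By Sturm's theorem, $T_\mu$ has at most $(s_0/\pi)\ln(1/\mu)+O(1)$ negative eigenvalues.

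The resonances $\mu_n>\mu$ already number $(s_0/\pi)\ln(1/\mu)-O(1)$. They therefore include all but finitely many of the resonances, and they are consecutive for large $n$.

*The final form.* Since $b_0\hat b_0\ne0$, the phase $\arg b-\arg\hat b$ is analytic at $\mu=0$. We absorb its constant term, together with any fixed shift of the label $n$, into the length $\ell$. As $s(\varepsilon)$ is analytic in $\mu$, this changes the remaining phase only by an analytic function that vanishes at $\mu=0$. Truncating the exponent and the phase after second order costs $O(\mu^3\ln\mu)$. Equation (S13), evaluated at $\mu_n=-1/a_-^{(n)}$, then becomes Eq. (5). ∎
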